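\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[noabbrev,capitalise,nameinlink]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\zo}{\{0,1\}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sd}{\mathsf{sd}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\row}{\mathsf{row}}

\title{Adjacency Labels for Graphs of Bounded Symmetric Difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph has symmetric difference at most $k$ if each of its induced subgraphs on two or more
vertices has two vertices whose neighborhoods differ in at most $k$ other vertices. We give
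adjacency labels of $O(k \log^2 n)$ bits for these graphs, improving the $\widetilde O(\sqrt n)$
bound of Bonnet, Duron, Sylvester, and Zamaraev [MFCS, 2024]. We also show that, for a fixed
constant $k$, labels of $\Omega(\log n \sqrt{\log\log n})$ bits are necessary. Bounded symmetric
difference therefore does not imply an implicit representation, which answers a question of Alecu,
Alekseev, Atminas, Lozin, and Zamaraev [Discrete Mathematics, 2023]. The upper bound uses an XOR
cancellation resembling the one that Esperet, Harms, and Zamaraev used for Cartesian products, and the lower bound
adapts an entropy argument from multilevel coding.
\end{abstract}

\section{Introduction}

This paper determines, within a logarithmic factor, the length of adjacency labels for graphs of
bounded symmetric difference. We show that polylogarithmic labels always exist and that logarithmic
labels in general do not, which settles a question raised in \cite{AAA+23} and studied further in
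\cite{BDSZ24}.

\paragraph*{Adjacency labeling.}
An \emph{adjacency labeling scheme} for a class of graphs is a single function
$D : \zo^* \times \zo^* \to \zo$, the \emph{decoder}, with the following property: the vertices $x$
of any graph in the class can be given strings $\ell(x)$ so that $D(\ell(x),\ell(y)) = 1$ precisely
when $xy$ is an edge. Its \emph{size} is the length of the longest label, as a function of the
number $n$ of vertices. A scheme of size $O(\log n)$ is called an \emph{implicit representation}
\cite{KNR92,Mul88}, and a class has one exactly when it has induced-universal graphs of polynomial
order.

Since the labels determine the graph, a class with an implicit representation must be
\emph{factorial}, meaning that it has at most $2^{O(n \log n)}$ graphs on the vertex set $[n]$. The
Implicit Graph Conjecture predicted the converse for \emph{hereditary} classes, those closed under
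deleting vertices. Hatami \& Hatami \cite{HH22} disproved it, so one would like to know which
structural conditions do guarantee short labels.

\paragraph*{Symmetric difference.}
For distinct vertices $x,y$ of a graph $H$, let $\sd_H(x,y)$ be the number of vertices outside
$\{x,y\}$ that are adjacent to exactly one of them. A graph $G$ has \emph{symmetric difference} at
most $k$ if every induced subgraph $H$ with at least two vertices contains a pair with
$\sd_H(x,y) \leq k$. We write $\cS_k$ for the class of these graphs, and assume throughout that
$k \geq 1$. The parameter is due to Alecu, Atminas, \& Lozin \cite{AAL21}, and Alecu, Alekseev,
Atminas, Lozin, \& Zamaraev \cite{AAA+23} asked whether every class on which it is bounded has an
implicit representation. There are three reasons to be interested in the answer.

First, the condition is very general. It holds for classes of bounded degeneracy and for classes of
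bounded twin-width, which have implicit representations by quite different arguments
\cite{KNR92,BGK+21}, and it holds for classes of bounded flip-width \cite{Tor23}. By Haussler's
packing lemma \cite{Hau95}, it also holds for hereditary classes of linear neighborhood complexity.
These have labels of size $O(\log^2 n)$ \cite{BDSZ25}, and Sylvester, Zamaraev, \& Zhukovskii
\cite{SZZ26} recently proved that they include all hereditary small classes.

Second, graphs in $\cS_k$ have a compact encoding that is hard to distribute. We can delete the
vertices one at a time, describing each by a surviving vertex and a list of at most $k$ differences.
This takes $O(k \log n)$ bits per vertex, so $\cS_k$ is factorial, but to recover one adjacency we
may have to follow a long chain of descriptions. Bonnet, Duron, Sylvester, \& Zamaraev
\cite{BDSZ24} turned such a deletion order into labels of $\widetilde O(\sqrt n)$ bits for fixed
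$k$, which to our knowledge is the best previous bound for $\cS_k$. They also showed that
$\widetilde O(\sqrt n)$ cannot be improved by more than a polylogarithmic factor if one assumes only
that a deletion order exists.

Finally, the counting method of \cite{HH22,BDS+24} cannot give a negative answer. It chooses a few
graphs from a family with $2^{\omega(n \log n)}$ members, and $\cS_k$ contains no family that large.

\paragraph*{Results and techniques.}
Our main result is the following.

\begin{theorem}
\label{thm:main}
The classes $\cS_k$ satisfy:
\begin{enumerate}[itemsep=0pt]
\item For every $k \geq 1$, $\cS_k$ has an adjacency labeling scheme of size $O(k \log^2 n)$.
\item Every adjacency labeling scheme for $\cS_{3200}$ has size
$\Omega(\log n \sqrt{\log\log n})$.
\end{enumerate}
\end{theorem}

\noindent
This answers the question of \cite{AAA+23}:

\begin{corollary}
Every class of bounded symmetric difference has induced-universal graphs of order $n^{O(\log n)}$,
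but some hereditary class of bounded symmetric difference has no implicit representation.
\end{corollary}

One step of the upper bound resembles the XOR-labels of Esperet, Harms, \& Zamaraev
\cite{EHZ23}. They give a vertex of a Cartesian product the XOR of the labels of its coordinates.
When two vertices are close in Hamming distance, the coordinates they share cancel, however many
there are, and what is left has a short description. Our graphs are not products, but the
\emph{rows of their adjacency matrices} have this form. Each row is an XOR of intervals, selected by
a point of a hypercube, and most of these points lie close to another. This lets us discard half of
the rows for $O(k \log n)$ bits per vertex. We then use heredity to start afresh on what remains,
which is how we avoid the $\sqrt n$ barrier. Our encoder computes the XOR itself, so it does not
need the Sidon sets or the hashing of \cite{EHZ23}. The decomposition into intervals is a parity
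version of the signed tree models of \cite{BDSZ24}.

The lower bound uses a different idea. We superimpose random matchings between blocks of very
different sizes, and show that each label must pay for each scale separately, although the large
scales contribute almost nothing to the entropy of the graph. The inequality behind this is the one
used for priority encoding and multilevel diversity coding \cite{ABE+96,RYH97}. Contributions from
many scales are also added up in the lower bound of \cite{GPPR04} for distance labels in trees. Most
of our work goes into arranging the scales so that the symmetric difference stays bounded.

We do not determine the exact label size: a factor of $\log n/\sqrt{\log\log n}$ separates the two
parts of \cref{thm:main}. We have also made no effort to reduce the constant $3200$. The encoder and
decoder for the upper bound are deterministic and run in polynomial time; see \cref{section:time}.

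\section{Adjacency Labeling Scheme}

\paragraph*{Notation.}
Graphs are finite, simple, and undirected, and logarithms have base 2. We write $\oplus$ for
entrywise addition modulo 2, and $\dist$ for Hamming distance. Given a graph $G$ and sets
$R, C \subseteq V(G)$, which may overlap, $M[R,C]$ is the submatrix of the adjacency matrix $M$ with
rows $R$ and columns $C$. Once $R$ and $C$ are linearly ordered, a \emph{rectangle} is a set
$I \times J$ where $I$ is an interval of $R$ and $J$ is an interval of $C$. We identify intervals
and rectangles with their indicator vectors and matrices.

\paragraph*{Strategy.}
To decide whether $x$ and $y$ are adjacent, we replace them by representatives in smaller and
smaller submatrices, and record whether each replacement flips the answer. There are three phases:
\begin{enumerate}[itemsep=0pt]
\item Write a submatrix as the XOR of a linear number of rectangles.
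\item Show that every row then differs by a few intervals from a row in a set of half the size.
\item Repeat, always halving the longer side, until a single entry is left.
\end{enumerate}

\subsection{Phase 1: Few Rectangles}

This is the only phase that uses the definition of $\cS_k$.

\begin{lemma}
\label{lemma:rectangles}
Let $G \in \cS_k$ and let $R, C \subseteq V(G)$ be nonempty. Then $R$ and $C$ can be ordered so that
$M[R,C]$ is the XOR of at most $(2k+2)(|R|+|C|)$ rectangles.
\end{lemma}
\begin{proof}
We show that every nonempty $U \subseteq V(G)$ has an order for which $M[U,U]$ is the XOR of at most
$(2k+2)|U|$ rectangles. The lemma follows by taking $U = R \cup C$ and intersecting each rectangle
with $R \times C$.

If $|U| = 1$ then $M[U,U]$ is zero. Otherwise choose distinct $u,v \in U$ with
$\sd_{G[U]}(u,v) \leq k$, and apply induction to $U \setminus \{v\}$. Insert $v$ into the order
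immediately after $u$, and add $v$ to every side of a rectangle that contains $u$. All sides remain
intervals. The XOR of the enlarged rectangles is the matrix in which the row and column of $v$ are
copies of those of $u$. It can differ from $M[U,U]$ only at $(u,v)$, at $(v,u)$, and at the entries
$(v,w)$ and $(w,v)$ for the at most $k$ vertices $w$ counted by $\sd_{G[U]}(u,v)$. We correct each
of these at most $2k+2$ entries with a $1 \times 1$ rectangle.
\end{proof}

\subsection{Phase 2: Cancellation}

A single row may meet a large fraction of the rectangles, so we cannot afford to list them. Instead
we compare the row with another that meets almost the same ones. Write $\row(x) \in \zo^C$ for the
row of $x$ in $M[R,C]$.

\begin{lemma}
\label{lemma:cancel}
Suppose $M[R,C]$ is the XOR of $p$ rectangles and $|R| = r \geq 2$. Then there are a set
$R' \subseteq R$ with $|R'| \leq r/2$ and a map $\rho : R \to R'$ such that, for every $x \in R$,
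the vector $\row(x) \oplus \row(\rho(x))$ is the XOR of at most $8p/r$ intervals of $C$.
\end{lemma}
\begin{proof}
Let the rectangles be $I_1 \times J_1, \dotsc, I_p \times J_p$. Map each $x \in R$ to the point
$\chi(x) \in \zo^p$ whose $j$th coordinate is 1 when $x \in I_j$. Then $\row(x)$ is the XOR of the
intervals $J_j$ with $\chi(x)_j = 1$. For two rows, the coordinates on which the points agree
cancel:
\begin{equation}
\label{eq:cancel}
  \row(x) \oplus \row(x') = \bigoplus_{j \,:\, \chi(x)_j \neq \chi(x')_j} J_j \,.
\end{equation}
List $R$ in order as $x_1, \dotsc, x_r$, and put $w_i = \dist(\chi(x_{i-1}), \chi(x_i))$ for
$2 \leq i \leq r$. Each $I_j$ is an interval, so each coordinate changes at most twice along the
list, and $\sum_i w_i \leq 2p$.

Split the list greedily into runs. A run that starts at $x_a$ continues to the last $x_b$ for which
$w_{a+1} + \dotsb + w_b \leq 8p/r$. For every run but the last we have
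$w_{a+1} + \dotsb + w_{b+1} > 8p/r$, and these sums involve disjoint sets of indices. Hence there
are fewer than $1 + r/4$ runs, so at most $\lceil r/4 \rceil \leq r/2$. Let $R'$ consist of the
first element of each run, and let $\rho(x)$ be the first element of the run of $x$. The triangle
inequality gives $\dist(\chi(x), \chi(\rho(x))) \leq 8p/r$, and we conclude by \eqref{eq:cancel}.
\end{proof}

\subsection{Phase 3: Recursion}

The rectangles of $M[R,C]$ restrict to $M[R',C]$, but there are just as many of them, so reusing
them would double the cost at each step. We therefore discard the rectangles and the orders after
every step. The first part of \cref{thm:main} follows from \cref{lemma:rectangles} and the next
lemma, with $q = 2k+2$.

\begin{lemma}
\label{lemma:recursion}
Let $q \geq 1$, and consider the graphs in which every nonempty submatrix $M[R,C]$ is, under
suitable orders, the XOR of at most $q(|R|+|C|)$ rectangles. These graphs have an adjacency labeling
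scheme of size $O(q \log^2 n)$.
\end{lemma}
\begin{proof}
Let $G$ be such a graph on $n \geq 2$ vertices. We define sets $R_t, C_t \subseteq V(G)$ and maps
$\alpha_t : V(G) \to R_t$ and $\beta_t : V(G) \to C_t$. Initially $R_0 = C_0 = V(G)$ and both maps
are the identity. While $|R_t| \cdot |C_t| > 1$, we perform round $t$ as follows.

If $|R_t| \geq |C_t|$, the round is a \emph{row round}. Write $M[R_t,C_t]$ as the XOR of at most
$2q|R_t|$ rectangles, and obtain $R'$ and $\rho$ from \cref{lemma:cancel}. Set $R_{t+1} = R'$ and
$\alpha_{t+1} = \rho \circ \alpha_t$, and keep $C_{t+1} = C_t$ and $\beta_{t+1} = \beta_t$. Every
vertex $v$ appends to its label:
\begin{enumerate}[itemsep=0pt]
\item A list of at most $16q$ intervals of $C_t$, given by the positions of their endpoints, whose
XOR is $\row(\alpha_t(v)) \oplus \row(\alpha_{t+1}(v))$.
\item The position of $\beta_t(v)$ in the order on $C_t$.
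\end{enumerate}
If $|R_t| < |C_t|$, the round is a \emph{column round}, and we do the same with rows and columns
exchanged. The product $|R_t| \cdot |C_t|$ at least halves in each round, so the process ends after
$T \leq 2 \log n$ rounds. Every label also records $n$, $T$, the kind of each round, and the unique
entry $z$ of $M[R_T,C_T]$. Each round contributes $O(q \log n)$ bits, for a total of
$O(q \log^2 n)$.

Given the labels of $x$ and $y$, the decoder computes one bit $z_t$ per round. In a row round, $z_t$
is the parity of the number of intervals in the list of $x$ that contain the position stored by $y$.
In a column round, it uses the list of $y$ and the position stored by $x$. In both cases
\[
  z_t = M[\alpha_t(x), \beta_t(y)] \oplus M[\alpha_{t+1}(x), \beta_{t+1}(y)] \,.
\]
The decoder outputs $z_0 \oplus \dotsb \oplus z_{T-1} \oplus z$, which telescopes to $M[x,y]$.
\end{proof}

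\section{Optimality up to a Logarithmic Factor}
\label{section:lower}

We turn to the second part of \cref{thm:main}. We construct a random graph, show that it usually
belongs to $\cS_{3200}$, and then bound its label size.

\subsection{The Construction}

Let $K \geq 2$ and $L = K^2$. Put $b_0 = 1$, let $b_1$ be the least power of two that is at least
$2^{10}K$, and put $b_{i+1} = b_i^{20}$ for $1 \leq i \leq L$. Let $N \geq b_{L+1}$ be a power of
two.

The vertex set consists of $2K$ disjoint \emph{parts} $A_1, \dotsc, A_K, B_1, \dotsc, B_K$, each a
copy of $\{0, \dotsc, N-1\}$. A \emph{block} is a subset of one part of the form
$\{a2^j, \dotsc, (a+1)2^j - 1\}$, and an \emph{$i$-block} is a block of size $b_i$. Any two blocks
are nested or disjoint.

Number the $L$ pairs $(A_a, B_{a'})$ arbitrarily by $1, \dotsc, L$, and call the members of the
$i$th pair the \emph{parts of level $i$}. For each $i \in [L]$, let $\pi_i$ be a perfect matching
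between the $i$-blocks of the two parts of level $i$. A matched pair of blocks is a \emph{link} of
level $i$, and the two blocks are its \emph{ends}. If $x$ lies in one end, we say that the link
\emph{contains} $x$, and call the other end the \emph{far end}. For $\pi = (\pi_1, \dotsc, \pi_L)$,
the graph $G_\pi$ joins two vertices when they lie in opposite ends of a link.

Two features of this definition will matter: each level involves only two parts, and
\begin{equation}
\label{eq:one-link}
\text{for each vertex $x$ and part $P$, at most one link contains $x$ and has its far end in $P$.}
\end{equation}

For $l \in [L]$, let $\Gamma_l$ be the multigraph whose vertices are the $l$-blocks of all $2K$
parts, and which has one edge for each link of level at most $l$, joining the $l$-blocks that
contain its ends. Call $\pi$ \emph{sparse} if, for every $l \in [L]$ and every
$s \leq N/b_l^{10}$, any $s$ vertices of $\Gamma_l$ span at most $3s/2$ edges.

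\begin{lemma}
\label{lemma:sparse}
At least half of all choices of $\pi$ are sparse.
\end{lemma}
\begin{proof}
Choose the matchings independently and uniformly. Fix $l \in [L]$ and a set $S$ of $s$ vertices of
$\Gamma_l$, where $1 \leq s \leq N/b_l^{10}$. A \emph{candidate} of level $i \leq l$ is a pair of
$i$-blocks, one from each part of level $i$, both contained in members of $S$. Give it the value
$3b_i/N$.

Writing $m = N/b_i$, the probability that $t$ given candidates of level $i$ are all links is either
0 or $(m-t)!/m! \leq (m!)^{-t/m} \leq (3/m)^t$. By independence of the levels, the probability that
any given set of candidates are all links is at most the product of their values. If $S$ has $s'$
and $s''$ members in the two parts of level $i$, the candidates of that level have total value
$s's''(b_l/b_i)^2 \cdot 3b_i/N$. Different levels use different pairs of parts, so the total value
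of all candidates is $W \leq 3s^2b_l^2/N$.

Let $t$ be the least integer greater than $3s/2$. Since $3W/t \leq 6sb_l^2/N \leq 1$, the
probability that $S$ spans at least $t$ edges is at most
\[
  \frac{W^t}{t!} \leq \left(\frac{3W}{t}\right)^t \leq \left(\frac{6sb_l^2}{N}\right)^{3s/2} .
\]
There are at most $\binom{2KN}{s} \leq (6KN/s)^s$ choices for $S$. The probability that some set of
size $s$ in $\Gamma_l$ spans too many edges is therefore at most
\[
  \left( 90 K b_l^3 \sqrt{s/N} \right)^s \leq \left( \frac{90K}{b_l^2} \right)^s
  \leq \left( \frac{1}{10 b_l} \right)^s .
\]
The sum of these bounds over all $s$ and $l$ is less than $1/2$.
\end{proof}

\subsection{Bounding the Symmetric Difference}

Consider a set $Z$ of vertices. The levels with far more than $|Z|$ blocks are sparse on $Z$, and
the levels with far fewer than $|Z|$ blocks cannot tell many vertices of $Z$ apart. Because the
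block sizes grow so quickly, only one level lies in between, and it touches only two parts.

\begin{lemma}
\label{lemma:sd}
If $\pi$ is sparse, then $G_\pi \in \cS_{3200}$.
\end{lemma}
\begin{proof}
Suppose that $Z$ is a set of at least two vertices with
\begin{equation}
\label{eq:far}
  \sd_{G_\pi[Z]}(x,y) > 3200 \qquad \text{for all distinct } x,y \in Z \,.
\end{equation}
Let $l$ be the largest element of $[L]$ with $|Z| \leq N/b_l^{10}$, or $l = 0$ if there is none.
Call a link \emph{fine} if its level is at most $l$. If $l < L$, call the two parts of level $l+1$
\emph{special}. All other parts are \emph{ordinary}, and we apply these words also to the vertices
and blocks of a part. At most one $A_a$ and one $B_{a'}$ are special, so by \eqref{eq:one-link} each
vertex is contained in at most one link whose far end is special.

The \emph{weight} of a block is the number of vertices of $Z$ in it, and a \emph{cell} is an
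$l$-block of positive weight. A link is \emph{active} if it is fine and both ends have positive
weight. Let $\Gamma$ be the multigraph on the cells whose edges are the active links. There are at
most $|Z|$ cells, so any $s$ of them span at most $3s/2$ edges of $\Gamma$. (If $l=0$ there are no
edges.) The \emph{fine degree} of $x \in Z$ is the number of its neighbors in $Z$ through fine
links. Call $x$ \emph{low} if it is ordinary and has fine degree at most $1600$.

\medskip\noindent
\emph{Step 1: there are few low vertices.}
If $l = L$ then every link is fine, so by \eqref{eq:far} at most one vertex is low. If $l < L$, a
link that is not fine and has an ordinary end has level at least $l+2$. Two low vertices in the same
$(l+2)$-block are then distinguished only through fine links, contrary to \eqref{eq:far}. So in this
case the number of low vertices is at most the number of $(l+2)$-blocks, which is
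\[
  X = 2KN/b_{l+2} \,.
\]

\medskip\noindent
\emph{Step 2: a cell of degree $d$ in $\Gamma$ has weight at most $d+1$.}
Blocks are nested or disjoint, so the $d$ active links at the cell divide its vertices into at most
$d+1$ classes, according to which links contain them. A link that is not fine contains all of the
cell or none of it. Two vertices of $Z$ in the same class would therefore have the same neighbors in
$Z$, contrary to \eqref{eq:far}.

\medskip
Call a cell a \emph{core cell} if its degree is at least $40$, and let $c$ be the number of core
cells. Every other cell has degree at most $39$ and weight at most $40$.

\medskip\noindent
\emph{Step 3: if $c \geq 1$, there are more than $c$ low vertices.}
Call an active link at a core cell \emph{bad} if it leads to another core cell, or to a non-core
cell that has at least two active links to core cells. There are at most $3c/2$ links of the first
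kind. If there are $f$ links of the second kind, they lead to at most $f/2$ non-core cells, so
$f \leq \frac32(c + f/2)$, which gives $f \leq 6c$. Summing over the core cells, we count at most
$3c + 6c = 9c$ incidences with bad links. Hence more than $c/2$ core cells have at most $18$ bad
links. Let $Q$ be one of them.

Call an active link at $Q$ \emph{useful} if it is not bad, its end in $Q$ has weight at most $19$,
and its other end is ordinary. We claim that $Q$ has at least two useful links.

Suppose first that $Q$ has weight at most $19$. It has at least $40$ active links, of which at most
$18$ are bad and at most $19$ lead to a special part. The claim follows.

Now suppose that $Q$ has weight at least $20$. Take a minimal block $Q' \subseteq Q$ of weight at
least $20$, so that every block strictly inside $Q'$ has weight at most $19$. As in Step 2, the bad
links divide $Q'$ into at most $19$ classes, so some distinct $x,y \in Z \cap Q'$ are contained in
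the same bad links. Any vertex of $Z$ adjacent to exactly one of $x,y$ lies in the far end of an
active link containing exactly one of them. Such a link is not bad, so its far end lies in a
non-core cell and has weight at most $40$. By \eqref{eq:far} there are more than $80$ such links.
The end in $Q$ of each is strictly inside $Q'$, and at most two of them lead to a special part. The
claim follows again.

A useful link leads to an ordinary non-core cell that has no other active link to a core cell. Every
vertex of $Z$ in that cell has fine degree at most $19 + 39 \cdot 40 \leq 1600$, so it is low.
Distinct useful links, whether at the same core cell or at different ones, lead to distinct cells.
This gives more than $2 \cdot c/2$ low vertices.

\medskip\noindent
\emph{Step 4: counting $Z$.}
An ordinary vertex of $Z$ whose cell is neither a core cell nor adjacent to one has fine degree at
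most $39 \cdot 40$, and so is low. If $l = L$, Steps 1 and 3 give $c = 0$. Then every vertex of $Z$
is low and $|Z| \leq 1$, a contradiction.

Hence $l < L$, and Steps 1 and 3 give $c \leq X$. Every cell has degree at most $Kb_l$ and weight at
most $b_l$, so the number of ordinary vertices in $Z$ is at most
\[
  X + Xb_l + XKb_l^2 \leq 3Kb_l^2 X \,.
\]
Call a special vertex of $Z$ \emph{touched} if its fine degree is positive, and \emph{untouched}
otherwise. The links between the two special parts are not fine, so a touched vertex is joined by a
fine link to an ordinary vertex of $Z$. Each ordinary vertex is joined by fine links to at most
$b_l$ special vertices. There are therefore at most $3Kb_l^3X$ touched vertices.

Two untouched vertices in the same $(l+1)$-block would have the same neighbors in $Z$, so each
$(l+1)$-block holds at most one. It follows that at most $3Kb_l^3X$ untouched vertices are joined to
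a touched vertex by a link of level $l+1$. Every other untouched vertex has at most one neighbor in
$Z$ through links of level at most $l+1$. By \eqref{eq:far}, no two of these share an $(l+2)$-block,
so there are at most $X$ of them. Altogether,
\[
  |Z| \leq 3Kb_l^2X + 6Kb_l^3X + X \leq \frac{20K^2b_l^3N}{b_{l+2}}
  \leq \frac{b_{l+1}^5 N}{b_{l+1}^{20}} \leq \frac{N}{b_{l+1}^{10}} \,,
\]
where we used $b_{l+1} \geq 2^{10}K$. This contradicts the choice of $l$.
\end{proof}

\subsection{Bounding the Label Size}

The matching $\pi_i$ can be read from the labels of one vertex in each $i$-block, and there are
$b_i$ disjoint ways to choose these vertices. The labels must therefore hold $b_i$ copies of
$\pi_i$. The next lemma shows that the costs of the different levels add up. We write $H$ for
Shannon entropy.

\begin{lemma}
\label{lemma:entropy}
Fix a decoder, and suppose that for every sparse $\pi$ the graph $G_\pi$ has a correct labeling with
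at most $s$ bits per vertex. Then
\[
  s + 1 \geq \frac{K}{2} \left( \log \frac{N}{b_L} - 3 \right) .
\]
\end{lemma}
\begin{proof}
Fix one such labeling for each sparse $\pi$, and choose $\pi$ uniformly among the sparse tuples. For
a set $T$ of vertices, let $\ell(T)$ be the random tuple of their labels. Write $\pi_{>i}$ for
$(\pi_{i+1}, \dotsc, \pi_L)$, and $\pi_{\geq i}$ similarly.

By \cref{lemma:sparse}, $H(\pi) \geq \sum_i \log ((N/b_i)!) - 1$. On the other hand,
$H(\pi) = \sum_i H(\pi_i \mid \pi_{>i})$, and the $i$th term is at most $\log((N/b_i)!)$. No term
can then fall short of this bound by more than 1. Using $\log(m!) \geq m(\log m - 2)$ and
$b_i \leq N$, we get
\begin{equation}
\label{eq:level}
  b_i \cdot H(\pi_i \mid \pi_{>i}) \geq N\left(\log \frac{N}{b_i} - 3\right)
  \qquad \text{for all } i \in [L] \,.
\end{equation}

For $i \in [L]$ and $0 \leq r < b_i$, let $T_{i,r}$ consist of the vertices, in all parts, that are
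congruent to $r$ modulo $b_i$. Define $h_0 = 0$ and
\[
  h_i = \sum_{r=0}^{b_i-1} H(\ell(T_{i,r}) \mid \pi_{>i}) \,.
\]
The set $T_{i,r}$ has one vertex in every $i$-block, and all edges between the two parts of level
$i$ come from $\pi_i$. So the decoder recovers $\pi_i$ from $\ell(T_{i,r})$, and the chain rule
gives
\[
  h_i = b_i \cdot H(\pi_i \mid \pi_{>i}) + \sum_{r=0}^{b_i-1} H(\ell(T_{i,r}) \mid \pi_{\geq i}) \,.
\]
The last sum is at least $h_{i-1}$. This is trivial for $i=1$. For $i \geq 2$ it follows from
subadditivity of entropy, because $T_{i-1,r'}$ is the disjoint union of the sets $T_{i,r}$ with
$r \equiv r' \pmod{b_{i-1}}$. By induction and \eqref{eq:level},
\[
  h_L \geq \sum_{i=1}^L b_i \cdot H(\pi_i \mid \pi_{>i})
  \geq K^2 N \left(\log \frac{N}{b_L} - 3\right) .
\]
Finally, the sets $T_{L,r}$ partition the $2KN$ vertices and each label takes fewer than $2^{s+1}$
values, so $h_L \leq 2KN(s+1)$.
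\end{proof}

\begin{proof}[Proof of the second part of \cref{thm:main}]
Let $n$ be large, let $K = \lfloor \frac13 \sqrt{\log\log n} \rfloor$, and let $N$ be the largest
power of two with $2KN \leq n$. Then $\log N = (1-o(1))\log n$, while
\[
  \log b_{L+1} = 20^{K^2} \log b_1 \leq \sqrt{\log n} \cdot (11 + \log K) = o(\log n) \,.
\]
So $N \geq b_{L+1}$, as the construction requires, and $\log(N/b_L) = (1-o(1))\log n$.

For sparse $\pi$, add isolated vertices to $G_\pi$ until it has $n$ vertices. By \cref{lemma:sd} the
result is in $\cS_{3200}$: a vertex set with two or more original vertices contains a suitable pair
of them, and in any other set there are no edges. A scheme of size $s(n)$ for $\cS_{3200}$ therefore
labels each such $G_\pi$ with at most $s(n)$ bits per vertex, and \cref{lemma:entropy} gives
$s(n) = \Omega(K \log n) = \Omega(\log n \sqrt{\log\log n})$.
\end{proof}

\section{Time Complexity}
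\label{section:time}

The decoder of \cref{lemma:recursion} only compares positions with endpoints of intervals, so it
runs in time linear in the length of the labels.

The encoder is deterministic and does not need to know $k$. In \cref{lemma:rectangles} it can always
choose a pair minimizing $\sd$, and \cref{lemma:cancel} refers only to the number of rectangles
actually produced. In a round with $U = R_t \cup C_t$, the table of values $\sd_{G[U]}(u,v)$ takes
$O(|U|^3)$ word operations to compute and $O(|U|^2)$ to update after each deletion. Maintaining the
at most $O(|U|^2)$ rectangles and forming the runs fit within the same total of $O(|U|^3)$. Since
$\max(|R_t|, |C_t|)$ at least halves every two rounds, all labels are computed in $O(n^3)$ word
operations.

\begin{thebibliography}{BDSZ25}

\bibitem[AAA+23]{AAA+23}
B.~Alecu, V.~E. Alekseev, A.~Atminas, V.~Lozin, and V.~Zamaraev.
Graph parameters, implicit representations and factorial properties.
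\emph{Discrete Mathematics}, 346, 2023.

\bibitem[AAL21]{AAL21}
B.~Alecu, A.~Atminas, and V.~Lozin.
Graph functionality.
\emph{Journal of Combinatorial Theory, Series B}, 147, 2021.

\bibitem[ABE+96]{ABE+96}
A.~Albanese, J.~Bl\"omer, J.~Edmonds, M.~Luby, and M.~Sudan.
Priority encoding transmission.
\emph{IEEE Transactions on Information Theory}, 42(6), 1996.

\bibitem[BDS+24]{BDS+24}
\'E.~Bonnet, J.~Duron, J.~Sylvester, V.~Zamaraev, and M.~Zhukovskii.
Tight bounds on adjacency labels for monotone classes.
In \emph{ICALP}, 2024.

\bibitem[BDSZ24]{BDSZ24}
\'E.~Bonnet, J.~Duron, J.~Sylvester, and V.~Zamaraev.
Symmetric-difference (degeneracy) and signed tree models.
In \emph{MFCS}, 2024.

\bibitem[BDSZ25]{BDSZ25}
\'E.~Bonnet, J.~Duron, J.~Sylvester, and V.~Zamaraev.
Adjacency labeling schemes for small classes.
In \emph{ITCS}, 2025.

\bibitem[BGK+21]{BGK+21}
\'E.~Bonnet, C.~Geniet, E.~J. Kim, S.~Thomass\'e, and R.~Watrigant.
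Twin-width II: small classes.
In \emph{SODA}, 2021.

\bibitem[EHZ23]{EHZ23}
L.~Esperet, N.~Harms, and V.~Zamaraev.
Optimal adjacency labels for subgraphs of Cartesian products.
In \emph{ICALP}, 2023.

\bibitem[GPPR04]{GPPR04}
C.~Gavoille, D.~Peleg, S.~P\'erennes, and R.~Raz.
Distance labeling in graphs.
\emph{Journal of Algorithms}, 53(1), 2004.

\bibitem[Hau95]{Hau95}
D.~Haussler.
Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis
dimension.
\emph{Journal of Combinatorial Theory, Series A}, 69(2), 1995.

\bibitem[HH22]{HH22}
H.~Hatami and P.~Hatami.
The implicit graph conjecture is false.
In \emph{FOCS}, 2022.

\bibitem[KNR92]{KNR92}
S.~Kannan, M.~Naor, and S.~Rudich.
Implicit representation of graphs.
\emph{SIAM Journal on Discrete Mathematics}, 5(4), 1992.

\bibitem[Mul88]{Mul88}
J.~H. Muller.
\emph{Local structure in graph classes}.
PhD thesis, Georgia Institute of Technology, 1988.

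\bibitem[RYH97]{RYH97}
J.~R. Roche, R.~W. Yeung, and K.~P. Hau.
Symmetrical multilevel diversity coding.
\emph{IEEE Transactions on Information Theory}, 43(3), 1997.

\bibitem[SZZ26]{SZZ26}
J.~Sylvester, V.~Zamaraev, and M.~Zhukovskii.
Small classes have linear neighbourhood complexity.
arXiv:2611.15299, 2026.

\bibitem[Tor23]{Tor23}
S.~Toru\'nczyk.
Flip-width: cops and robber on dense graphs.
In \emph{FOCS}, 2023.

\end{thebibliography}
\end{document}
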